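\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tZ}{\tilde Z}
\newcommand{\st}{\mathrm{st}}

\begin{document}

\title{A proof of Hausel's conjecture on $L^2$ harmonic forms on moduli spaces of Higgs bundles}
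\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The moduli space of stable $\SL_n$-Higgs bundles of degree coprime to $n$, on a curve of genus at least two, carries a complete hyperk\"ahler metric. We prove that it has no nonzero $L^2$ harmonic forms. In rank two, this was conjectured by Hausel in 1998. The result follows from a Hodge theorem for a class of K\"ahler manifolds with $\C^*$-actions. To prove that theorem, we split the pairing of two harmonic forms into a topological term and a contribution from infinity. The latter vanishes because of a uniform spectral gap for the Hodge Laplacians of certain degenerating K\"ahler metrics.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a complete, oriented Riemannian manifold, and $\cH^k(M)$ its space of $L^2$ harmonic $k$-forms. Such forms are closed, so there is a map $\cH^k(M)\to H^k(M)$. Its image always contains
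\[
H^k_!(M) := \im\bigl(H^k_c(M)\to H^k(M)\bigr),
\]
see \cite{Anderson, SS}. Whether there are any further $L^2$ harmonic forms depends on the geometry of $M$ at infinity.

This question has been asked for several hyperk\"ahler moduli spaces, in connection with S-duality; see the survey \cite{HauselS}. One of them is the moduli space $\cM$ of stable Higgs bundles with fixed determinant \cite{Hitchin87}. For rank two and odd degree, Hausel proved that $H^*_!(\cM)=0$, and conjectured that $\cH^*(\cM)=0$ (Conjecture 1 in \cite{Hausel98}). His topological result was extended to all ranks in \cite{GHS, Heinloth}. Hitchin \cite{Hitchin00} proved the conjecture outside the middle degree. To our knowledge, the middle degree has remained open in every rank and genus at least two.

For other spaces, $\cH^*(M)$ has been computed from a precise model for the metric at infinity. This was done for fibred boundary metrics by Hausel, Hunsicker and Mazzeo \cite{HHM}, for Hilbert schemes of points in $\C^2$ by Carron \cite{Carron} (three points) and Kottke and Rochon \cite{KR}, and for generic quiver varieties by Dimakis and Rochon \cite{DR}. The metric on $\cM$ is understood asymptotically over the regular part of the Hitchin base \cite{DN, Fredrickson, MSWW, Mochizuki}. But the singular fibres of the Hitchin map also extend to infinity, and we know of no model that covers all of them.

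We prove Hausel's conjecture, in all ranks, without such a model. One step resembles the index theorem of Hochs and Wang \cite{HW}. They split the index of a Dirac operator that is invertible at infinity into an interior term and a contribution from infinity. The latter is an integral, over a hypersurface in the end, of a regularised inverse of the operator. Their hypotheses, which include a warped product structure on the end, are not available for $\cM$. But there is a splitting of the same kind for the pairing of two $L^2$ harmonic forms:
\begin{equation}\label{eq intro}
\int_M\alpha\wedge\alpha' = [\alpha]\cdot[\alpha'] + \lim_{t\to\infty}\int_{N_t} d^{-1}(\alpha|_{N_t})\wedge\alpha'.
\end{equation}
In this formula,
\begin{itemize}
\item $M$ is a K\"ahler manifold with a $\C^*$-action as in Subsection \ref{sec setting}, for example $\cM$;
\item $[\alpha]\cdot[\alpha']$ is the intersection pairing on $H^*_!(M)$;
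\item $N_t$ is a level set of the moment map of the circle action;
\item $d^{-1}(\alpha|_{N_t})$ is any primitive of $\alpha|_{N_t}$.
\end{itemize}
We show that $d^{-1}$ has norm $O(\sqrt t)$ on invariant exact forms on $N_t$. This scaled version of invertibility at infinity forces the last term in \eqref{eq intro} to vanish. It follows that $\cH^*(M)\cong H^*_!(M)$, which is Theorem \ref{thm hodge}. Hausel's conjecture is a consequence, see Corollary \ref{cor Hausel}.

Most of the work is in the estimate for $d^{-1}$ on the K\"ahler quotients $N_t/S^1$, Theorem \ref{thm gap}. We first prove that the reciprocal of the spectral gap of the Hodge Laplacian on a compact K\"ahler orbifold is a Lipschitz function of the K\"ahler potential, for the \emph{supremum} norm. This allows us to replace the unknown quotient metrics by model metrics that degenerate only near a divisor with normal crossings. For the model, we patch local parametrices for $d$ to a global inverse, whose supports are controlled by the decomposition theorem.

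The Lipschitz estimate rests on a variation formula, which for eigenfunctions is due to Apostolov, Jakobson and Kokarev \cite{AJK}. Uniform Sobolev inequalities for functions on degenerating K\"ahler manifolds were obtained by other methods in \cite{GPSS}. Here we need forms of all degrees. The topological step is a variant of the description of perverse filtrations by generic flags, due to de Cataldo and Migliorini \cite{dCM}, which builds on a lemma of Beilinson \cite{Beilinson}.

\section{The main result}

All forms and cohomology groups have complex coefficients, and $d^c=i(\bar\partial-\partial)$. The letter $C$ denotes positive constants that may change from line to line. They never depend on the parameter $t$, or on the form being estimated. We write $x\asymp y$ if $C^{-1}y\le x\le Cy$.

\subsection{K\"ahler metrics adapted to a $\C^*$-action}\label{sec setting}

Let $M$ be a smooth, connected, noncompact, quasi-projective complex variety with an algebraic action by $\C^*$. We assume that there is a proper morphism
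\[
h=(h_0,\ldots,h_\nu)\colon M\to\C^{\nu+1},
\]
with $h_j(z\cdot x)=z^{e_j}h_j(x)$ for positive integers $e_j$. Set $r:=\max_j|h_j|^{1/e_j}$. Let $X$ be the vector field that generates the action by $S^1\subset\C^*$.

\begin{definition}
A K\"ahler metric on $M$ is \emph{adapted} if the action by $S^1$ is isometric and Hamiltonian, and on the set where $r\geq 1$,
\begin{equation}\label{eq adapted}
|X|\le Cr \quad\text{and}\quad |dh_j|\le Cr^{e_j-1}\quad\text{for all $j$}.
\end{equation}
\end{definition}

An adapted metric is complete, because $r$ is proper, and Lipschitz outside a compact set. So its $L^2$ harmonic forms are closed and coclosed. We make no assumptions on curvature or injectivity radius.

\subsection{The Hodge theorem}

If two classes in $H^*_!(M)$ have compactly supported representatives $\xi$ and $\xi'$, then their intersection pairing is $\int_M\xi\wedge\xi'$. It does not depend on these representatives.

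\begin{theorem}[Hodge theorem for adapted metrics]\label{thm hodge}
For every adapted K\"ahler metric on $M$ and every $k$, the map $\alpha\mapsto[\alpha]$ is an isomorphism
\[
\cH^k(M)\xrightarrow{\ \cong\ } H^k_!(M).
\]
It takes the pairing $\int_M\alpha\wedge\alpha'$ to the intersection pairing.
\end{theorem}

\begin{remark}
Some condition like \eqref{eq adapted} is necessary. The Taub--NUT metric on $\C^2$ is complete, K\"ahler and invariant under the scalar circle action, and it has a nonzero $L^2$ harmonic form; see \cite{Hitchin00}.
\end{remark}

Theorem \ref{thm hodge} is deduced in Section \ref{sec infinity} from a result on compact spaces. We call a complex orbifold \emph{algebraic} if its underlying analytic space is an algebraic variety. Orbifolds are assumed to have pure dimension. We use Hodge theory and the K\"ahler identities on compact orbifolds as on manifolds, see \cite{Baily}. The norm of a cohomology class is the $L^2$-norm of its harmonic representative.

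\begin{theorem}[Uniform spectral gap]\label{thm gap}
Let $(Z,\omega_0)$ be a compact, algebraic K\"ahler orbifold, and $f\colon Z\to\bP^\nu$ any morphism. Let $\eta$ be a positive multiple of the pullback of the Fubini--Study form. Suppose that
\[
\omega_t=\omega_0+t\eta+dd^c\varphi_t,\qquad t\geq 1,
\]
are K\"ahler forms, where the functions $\varphi_t$ are smooth and $\|\varphi_t\|_\infty\le Ct$. Write $\|\cdot\|_t$ for the $L^2$-norm defined by $\omega_t$. Then the following statements hold.
\begin{itemize}
\item[(a)] Every exact form $\alpha$ has a primitive $\beta$ with $\|\beta\|_t\le C\sqrt t\,\|\alpha\|_t$.
\item[(b)] Every class $c\in\eta H^*(Z)$ equals $\eta c'$ for a class $c'$ with $\|c'\|_t\le Ct\|c\|_t$.
\item[(c)] If $c\in H^*(Z)$ does not lie in $\eta H^*(Z)$, then $\|c+\eta c'\|_t$ has a positive lower bound independent of $t\geq1$ and $c'\in H^*(Z)$.
\end{itemize}
\end{theorem}

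Part (a) says that the positive eigenvalues of the Hodge Laplacian are at least $1/(Ct)$, in all degrees. The case where $f$ is the identity map shows that this order is optimal.

\subsection{Special cases}

Let $\Sigma$ be a compact Riemann surface of genus at least two. Fix $n\geq2$, and a line bundle on $\Sigma$ whose degree is coprime to $n$. Let $\cM$ be the moduli space of stable Higgs bundles $(E,\Phi)$ of rank $n$ with this determinant and with $\tr\Phi=0$. We equip it with Hitchin's $L^2$-metric.

\begin{corollary}[Hausel's conjecture]\label{cor Hausel}
We have $\cH^k(\cM)=0$ for all $k$.
\end{corollary}

The same then holds for the moduli orbifold of $\PGL_n$-Higgs bundles, which is a quotient of $\cM$ by a finite group.

For a second special case, let a compact Lie group $K$ act unitarily on a finite-dimensional vector space $W$, with quadratic moment map $\mu_K$. Let $\zeta$ be the central element defined by a character of $K$. Let $S\subset W$ be a closed subvariety, invariant under $K$ and under scalars. Suppose that $S$ is smooth along $S\cap\mu_K^{-1}(\zeta)$, and that $K$ acts freely on this set.

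\begin{corollary}\label{cor quotient}
For the K\"ahler quotient $M=(S\cap\mu_K^{-1}(\zeta))/K$, we have $\cH^*(M)\cong H^*_!(M)$.
\end{corollary}

If $S$ is the zero set of a complex moment map, then $M$ is a hyperk\"ahler quotient. For quiver varieties, the statement is the Vafa--Witten conjecture, treated under a genericity assumption in \cite{DR}. Both corollaries are proved in Section \ref{sec applications}.

\section{Degenerating K\"ahler metrics}

This section contains the proof of Theorem \ref{thm gap}. Proposition \ref{prop potential} controls the effect of a change of potential, and Proposition \ref{prop model} deals with a model metric. The two are combined in Subsection \ref{sec cover}.

\subsection{Eigenvalues and potentials}

For a K\"ahler form $\omega$ on a compact orbifold of complex dimension $m\geq1$, let $E(\omega)$ be the least positive eigenvalue of the Hodge Laplacian $\Delta$ on forms of all degrees. Then $E(\omega)^{-1/2}$ is the best constant in the inequality $\|\beta\|\le C\|d\beta\|$ for coexact forms $\beta$.

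\begin{proposition}\label{prop potential}
There is a constant $C_m$, depending only on $m$, such that for any two K\"ahler forms $\omega$ and $\omega+dd^c\varphi$,
\[
\left|\frac1{E(\omega+dd^c\varphi)}-\frac1{E(\omega)}\right|\le C_m\|\varphi\|_\infty.
\]
\end{proposition}

The proof uses an eigenvalue equation in which the metric only appears through wedge products with $\omega$. Let $\Lambda$ be the adjoint of $\omega\wedge{}$.

\begin{lemma}\label{lem eigenform}
Let $E>0$ be an eigenvalue of $\Delta$. There is a primitive eigenform $\gamma$ for $E$, of pure type, of norm one, and of degree $m-j$ with $j\geq1$, such that
\begin{equation}\label{eq eigen}
\omega^{j-1}\wedge dd^c\gamma+\frac Ej\,\omega^j\wedge\gamma=0.
\end{equation}
\end{lemma}
\begin{proof}
Take a unit eigenform $\gamma$ of pure type and of the lowest possible degree $m-j$. The operators $\Lambda$, $\partial^*$ and $\bar\partial^*$ commute with $\Delta$ and lower degrees, so they annihilate $\gamma$. Hence $\bar\partial^*\bar\partial\gamma=\frac E2\gamma$. The identities $[\Lambda,\bar\partial]=-i\partial^*$ and $[\Lambda,\partial]=i\bar\partial^*$ give
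\[
\Lambda\bar\partial\gamma=0\quad\text{and}\quad \Lambda dd^c\gamma=2i\Lambda\partial\bar\partial\gamma=-E\gamma.
\]
The map $\Lambda$ is injective in degrees above $m$, and $\bar\partial\gamma\neq0$. So $j\geq1$. Because $\Lambda(\omega\wedge\gamma)=j\gamma$, the form $dd^c\gamma+\frac Ej\omega\wedge\gamma$ lies in the kernel of $\Lambda$. Its degree is $m-j+2$, so it is annihilated by $\omega^{j-1}$. (If $j=1$, then it is zero.)
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop potential}]
For $s\in[0,1]$, write $\omega_s=\omega+s\,dd^c\varphi$ and $E_s=E(\omega_s)$. The dimension of $\ker\Delta$ is constant, so $E_s$ is continuous in $s$. Fix $s_0$, and consider a sequence of values $s\neq s_0$ that converges to $s_0$. Choose forms $\gamma_s$ for $\omega_s$ and $E_s$ as in Lemma \ref{lem eigenform}. By elliptic estimates, we may pass to a subsequence for which the type of $\gamma_s$ is constant, and $\gamma_s$ converges smoothly. The limit $\gamma$ has the properties in Lemma \ref{lem eigenform} for $\Omega:=\omega_{s_0}$ and $E:=E_{s_0}$.

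We wedge the equation \eqref{eq eigen} for $\gamma_s$ with $\bar\gamma$, and the conjugate of the equation for $\gamma$ with $\gamma_s$. After integration by parts in the second case, this gives
\[
\begin{split}
\int\Bigl(\omega_s^{j-1}\wedge dd^c\gamma_s+\frac{E_s}j\omega_s^j\wedge\gamma_s\Bigr)\wedge\bar\gamma&=0;\\
\int\Bigl(\Omega^{j-1}\wedge dd^c\gamma_s+\frac{E}j\Omega^j\wedge\gamma_s\Bigr)\wedge\bar\gamma&=0.
\end{split}
\]
By the Hodge--Riemann relations, $|\int\Omega^j\wedge\gamma\wedge\bar\gamma|=j!$. So if we subtract these equalities and divide by $s-s_0$, then we find that $(E_s-E)/(s-s_0)$ converges to a number $E'$ with
\begin{multline*}
-\frac{E'}j\int\Omega^j\wedge\gamma\wedge\bar\gamma
=(j-1)\int dd^c\varphi\wedge\Omega^{j-2}\wedge dd^c\gamma\wedge\bar\gamma\\
+E\int dd^c\varphi\wedge\Omega^{j-1}\wedge\gamma\wedge\bar\gamma.
\end{multline*}
The first term on the right is absent if $j=1$. By Stokes' theorem, the right hand side equals
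\[
(j-1)\int\varphi\,\Omega^{j-2}\wedge dd^c\gamma\wedge dd^c\bar\gamma+E\int\varphi\,\Omega^{j-1}\wedge dd^c(\gamma\wedge\bar\gamma).
\]
On the eigenspace for $E$, both $d$ and $d^c$ have norm at most $\sqrt E$. So the Leibniz rule and the Cauchy--Schwarz inequality give $|E'|\le C_mE^2\|\varphi\|_\infty$. It follows that all Dini derivatives of the continuous function $s\mapsto1/E_s$ are at most $C_m\|\varphi\|_\infty$ in absolute value, which implies the claim.
\end{proof}

\subsection{A model metric}\label{sec model}

Until the end of Subsection \ref{sec parametrices}, we fix a compact, algebraic K\"ahler orbifold $(\tZ,\tilde\omega)$, and a morphism
\[
F=(f_1,\ldots,f_\nu)\colon\tZ\to Q:=(\bP^1)^\nu.
\]
Let $D_a\subset\C\subset\bP^1$ be the open disc of radius $a$ around $0$. By Sard's theorem and compactness, we can choose the coordinates on the factors of $Q$ so that for every nonempty $I\subset\{1,\ldots,\nu\}$, the map $(f_i)_{i\in I}$ has no critical values in $(D_4)^I$. Write $Y_i:=f_i^{-1}(0)$; this set may be empty.

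\begin{lemma}\label{lem product}
For every $i$, there is a diffeomorphism $\Psi_i\colon\overline{D_3}\times Y_i\to f_i^{-1}(\overline{D_3})$ with $f_i(\Psi_i(z,y))=z$, such that for all $l\neq i$,
\[
f_l(\Psi_i(z,y))=f_l(y)\quad\text{whenever either side lies in $D_3$.}
\]
\end{lemma}
\begin{proof}
We lift the two coordinate vector fields on $D_4$ along $f_i$, in such a way that for $l\neq i$, the lifts are annihilated by $df_l$ on $f_l^{-1}(\overline{D_3})$. Near a point $x$ this is possible, because $f_i$ and the maps $f_l$ with $f_l(x)\in\overline{D_3}$ together form a submersion. The conditions are convex, so they are preserved by averaging over isotropy groups and by partitions of unity. Let $\Psi_i$ be parallel transport along rays, for the resulting connection. For $z\in D_3$, the lifts are tangent to the closed suborbifold $f_l^{-1}(z)$, so parallel transport preserves it.
\end{proof}

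Fix a form $\eta_0=\rho\,dx\wedge dy$ on $\bP^1$ with integral one, where $\rho\in C_c^\infty(D_1)$ is nonnegative. Set $\eta_i:=f_i^*\eta_0$ and $\tilde\eta:=\sum_{i=1}^\nu\eta_i$. For $t\geq1$, we write $\lambda:=\sqrt t$.

\begin{proposition}\label{prop model}
Let $\|\cdot\|_t$ be the $L^2$-norm defined by $\tilde\omega+t\tilde\eta$.
\begin{itemize}
\item[(a)] Every exact form $\alpha$ on $\tZ$ has a primitive $\beta$ with $\|\beta\|_t\le C\lambda\|\alpha\|_t$.
\item[(b)] There is a decomposition $H^*(\tZ)=\bigoplus_{l\in\Z}H_l$, independent of $t$, with $\tilde\eta H_{l-2}\subset H_l$ for all $l$, and with equality for $l\geq1$. For a fixed norm $|\cdot|$ on $H^*(\tZ)$, and $c=\sum_lc_l$ with $c_l\in H_l$,
\[
\|c\|_t\asymp\sum_l\lambda^{-l}|c_l|.
\]
\end{itemize}
\end{proposition}

We will prove this by comparing $\|\cdot\|_t$ to weighted $L^2$-norms for the fixed metric $\tilde\omega$. To define the weights, choose open discs
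\[
B^+\Subset B'^+\Subset D_1\quad\text{and}\quad B'^-\Subset B^-\Subset D_1,
\]
such that $B'^+$ and $B^-$ have disjoint closures. Consider the functions
\[
w_0:=1_{\overline{B^+}}-1_{B^-}\quad\text{and}\quad w_0':=1_{B'^+}-1_{\overline{B'^-}}
\]
on $\bP^1$. Define $w(z):=\sum_iw_0(z_i)$ and $w'(z):=\sum_iw'_0(z_i)$ for $z\in Q$. We use the same letters for the pullbacks of these functions to $\tZ$. Then $w\le w'$, the function $w$ is upper semicontinuous, and $w'$ is lower semicontinuous. So for all $a\in\Z$, the set
\[
\tZ_a:=\{x\in\tZ;\ w(x)\le a\}
\]
is open, and $\{w'>a\}$ is an open neighbourhood of its complement.

\subsection{A filtration by supports}

The topological input for Proposition \ref{prop model} is the following.

\begin{proposition}\label{prop filtration}
There is a decomposition $H^*(\tZ)=\bigoplus_lH_l$, with $\tilde\eta H_{l-2}\subset H_l$ for all $l$ and equality for $l\geq1$, such that for all $a\in\Z$,
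\begin{equation}\label{eq image}
\im\bigl(H^*_c(\tZ_a)\to H^*(\tZ)\bigr)=\bigoplus_{l\geq-a}H_l.
\end{equation}
Furthermore, a class in $H_c^*(\tZ_a)$ that maps to zero in $H^*(\tZ)$ already maps to zero in $H^*_c(\tZ_{a+1})$.
\end{proposition}

We use three results on perverse sheaves. Since $\tZ$ is a rational homology manifold, its constant sheaf is a shift of its intersection complex. In particular, $RF_*\C$ is Verdier self-dual up to a shift.
\begin{itemize}
\item The decomposition theorem (6.2.5 in \cite{BBD}): $RF_*\C\cong\bigoplus_b\cP_b[-b]$, for semisimple perverse sheaves $\cP_b$ of geometric origin on $Q$.
\item The hard Lefschetz theorem (6.2.10 in \cite{BBD}): for $l\geq0$, the $l$th power of an ample class maps $H^{-l}(Q,\cP_b)$ isomorphically onto $H^l(Q,\cP_b)$.
\item Artin vanishing (Theorem 10.3.8 in \cite{KS}): consider a $\C$-constructible complex on a Stein manifold, whose $k$th cohomology sheaf has support of dimension at most $-k$ for all $k$. Then its hypercohomology is zero in positive degrees.
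\end{itemize}

\begin{lemma}\label{lem vanishing}
Let $O^+,O^-\subset D_1$ be open discs with disjoint closures. Set $v_0=1_{O^+}-1_{\overline{O^-}}$ and $v(z)=\sum_iv_0(z_i)$. Let $\cP$ be a perverse sheaf on $Q$, a shift of which is a direct summand of $RF_*\C$. Then
\[
H^l(\{v\geq a\},\cP)=0\quad\text{for all integers $a$ and $l>-a$.}
\]
\end{lemma}
\begin{proof}
Write $T_b=\{v_0\geq b\}$. So $T_1=O^+$, the set $T_0=\bP^1\setminus\overline{O^-}$ is biholomorphic to a disc, and $T_{-1}=\bP^1$. For $0\le s\le\nu$, $a\in\Z$ and $a_i\in\{-1,0,1\}$, consider the open set
\[
W=\Bigl\{z\in Q;\ \sum_{i\le s}v_0(z_i)\geq a,\text{ and }z_i\in T_{a_i}\text{ for all }i>s\Bigr\}.
\]
We show by induction on $s$ that $H^l(W,\cP)=0$ for $l>-a-\sum_{i>s}a_i$. The lemma is the case $s=\nu$.

If $s=0$, then $W$ is empty for $a>0$, and it is enough to consider $a=0$ and $W=\prod_iT_{a_i}$. Let $I=\{i;\ a_i=1\}$ and $J=\{i;\ a_i=-1\}$. Let $W'\subset W$ be obtained by fixing the coordinates with indices in $I$ at a generic point of $(O^+)^I$. Applying Lemma \ref{lem product} for each $i\in I$ in turn, we see that $F^{-1}(W')$ is a deformation retract of $F^{-1}(W)$. So restriction from $W$ to $W'$ is an isomorphism on the cohomology of $RF_*\C$, and hence on that of $\cP$. By genericity, the $k$th cohomology sheaf of $\cP|_{W'}$ has support of dimension at most $-k-|I|$. By Artin vanishing, $\cP$ therefore has no cohomology above degree $-|I|$ on Stein open subsets of $W'$. Now $W'$ is the product of a polydisc and $(\bP^1)^J$. We cover each factor $\bP^1$ by two affine lines, and use Mayer--Vietoris sequences. This gives vanishing above degree $|J|-|I|=-\sum_ia_i$.

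If $s\geq1$, then $W=W_{-1}\cup W_0\cup W_1$, where $W_b$ is defined by
\[
\sum_{i<s}v_0(z_i)\geq a-b,\qquad z_s\in T_b,\qquad z_i\in T_{a_i}\text{ for }i>s.
\]
The induction hypothesis gives the required vanishing for each $W_b$. The set $W_b\cap W_{b+1}$ is defined by the same conditions with $T_b$ replaced by $T_{b+1}$, so its cohomology vanishes from one degree lower. Since $W_{-1}\cap W_1\subset W_0$, two Mayer--Vietoris sequences complete the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop filtration}]
Set $H_l:=\bigoplus_bH^l(Q,\cP_b)$. The class of $\tilde\eta$ is the pullback of an ample class on $Q$, so it maps $H_{l-2}$ into $H_l$. By the hard Lefschetz theorem, this map is surjective if $l\geq1$.

Let $\cP$ be one of the sheaves $\cP_b$, and let $U_a=\{w\le a\}\subset Q$. We claim that
\begin{align}
H^l_c(U_a,\cP)&=0\quad\text{if }l<-a;\label{eq van 1}\\
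H^l(Q\setminus U_a,\cP)&=0\quad\text{if }l\geq-a.\label{eq van 2}
\end{align}
For \eqref{eq van 1}, apply Lemma \ref{lem vanishing} with $v=-w$ to the Verdier dual of $\cP$. For \eqref{eq van 2}, note that the compact set $\{w\geq a+1\}$ has a basis of neighbourhoods of the form $\{v\geq a+1\}$, with $O^+$ slightly larger than $B^+$, and $O^-$ slightly smaller than $B^-$.

By the long exact sequence for $U_a\subset Q$, the map $H^l_c(U_a,\cP)\to H^l(Q,\cP)$ is zero if $l<-a$, and surjective if $l\geq-a$. Because $F$ is proper, summing over the sheaves $\cP_b$ gives \eqref{eq image}.

The last claim can also be checked for each $H^l_c(U_a,\cP)$ separately. By \eqref{eq van 1}, we may assume that $l\geq-a$. Then $H^{l-1}(Q\setminus U_{a+1},\cP)=0$ by \eqref{eq van 2}, so $H^l_c(U_{a+1},\cP)\to H^l(Q,\cP)$ is injective.
\end{proof}

\subsection{Weighted primitives}

In this subsection, $\|\cdot\|$ is the $L^2$-norm for $\tilde\omega$, and $\|\cdot\|_U$ is the $L^2$-norm over a subset $U$. Here and in the next subsection, we work with $L^2$ forms and distributional derivatives. This is enough for Proposition \ref{prop model}, because the primitive of least norm of a smooth exact form is smooth.

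\begin{lemma}\label{lem interior}
Let $K\subset U\subset\tZ$, with $K$ compact and $U$ open. There are an open neighbourhood $U'$ of $K$ and a constant $C$ such that the following holds for every closed form $\alpha$ on $\tZ$.
\begin{itemize}
\item[(a)] If $\alpha$ is exact, then there is an exact form $\alpha'$ that vanishes on $U'$, with $\|\alpha-\alpha'\|\le C\|\alpha\|_U$.
\item[(b)] The distance from $[\alpha]$ to the image of $H^*_c(\tZ\setminus K)$ is at most $C\|\alpha\|_U$.
\item[(c)] If $\alpha$ is supported in $K$ and its class in $H^*_c(U)$ is zero, then it has a primitive $\beta$ supported in $U$ with $\|\beta\|\le C\|\alpha\|$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose an open set $W$ with smooth boundary, such that $K\subset W\Subset U$. Let $\chi\in C_c^\infty(W)$ equal one on a neighbourhood $U'$ of $K$. By Hodge theory with absolute and relative boundary conditions, the maximal and minimal closed extensions of $d$ on $W$ have closed ranges. They compute the finite-dimensional spaces $H^*(W)$ and $H_c^*(W)$, respectively.

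In (a), write $\alpha|_W=d\beta$ with $\|\beta\|_W\le C\|\alpha\|_W$, and set $\alpha'=\alpha-d(\chi\beta)$. The same formula shows that the kernel of $H^*(\tZ)\to H^*(W)$ lies in the image of $H_c^*(\tZ\setminus K)$. This implies (b), because the class of $\alpha|_W$ has norm at most $C\|\alpha\|_W$. For (c), choose a larger set $W'\Subset U$ with smooth boundary, such that the finite-dimensional kernel of $H_c^*(W)\to H_c^*(U)$ maps to zero in $H_c^*(W')$. Then use the minimal extension of $d$ on $W'$, and extend the primitive by zero.
\end{proof}

\begin{lemma}\label{lem weighted}
Let $\lambda\geq1$.
\begin{itemize}
\item[(a)] Every exact form $\alpha$ has a primitive $\beta$ with $\|\lambda^w\beta\|\le C\lambda\|\lambda^{w'}\alpha\|$.
\item[(b)] Let $c=\sum_lc_l$, with $c_l\in H_l$. Then $\sum_l\lambda^{-l}|c_l|\le C\|\lambda^{w'}\alpha\|$ for every representative $\alpha$ of $c$. And $\|\lambda^w\alpha\|\le C\sum_l\lambda^{-l}|c_l|$ for some representative $\alpha$.
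\end{itemize}
\end{lemma}
\begin{proof}
(a) We may assume that $\|\lambda^{w'}\alpha\|=1$. For $-\nu\le a<\nu$, apply Lemma \ref{lem interior}(a) with $K=\{w>a\}$ and $U=\{w'>a\}$. This gives an exact form $\alpha_a$, supported in a fixed compact subset of $\tZ_a$, with
\[
\|\alpha-\alpha_a\|\le C\lambda^{-a-1}.
\]
The forms $\alpha_\nu:=\alpha$ and $\alpha_{-\nu-1}:=0$ have the same properties. For $-\nu\le a\le\nu$, the form $\alpha_a-\alpha_{a-1}$ is exact, is supported in a fixed compact subset of $\tZ_a$, and has norm at most $C\lambda^{-a}$. By Proposition \ref{prop filtration} and Lemma \ref{lem interior}(c), it has a primitive $\beta_a$ supported in $\tZ_{a+1}$, with $\|\beta_a\|\le C\lambda^{-a}$. So $\|\lambda^w\beta_a\|\le C\lambda$, and we take $\beta=\sum_a\beta_a$.

(b) By Lemma \ref{lem interior}(b), and \eqref{eq image} with $a=-l-1$,
\[
|c_l|\le C\|\alpha\|_{\{w'\geq-l\}}\le C\lambda^l\|\lambda^{w'}\alpha\|.
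\]
For the second claim, we use \eqref{eq image} to represent a basis of $H_l$ by fixed forms supported in $\tZ_{-l}$.
\end{proof}

\subsection{Local parametrices}\label{sec parametrices}

We now pass from weights to metrics, first on the disc $D_3$. Let $\|\cdot\|$ be the Euclidean $L^2$-norm there, and $\|\cdot\|_{\st}$ the $L^2$-norm for the stretched metric $(1+t\rho)|dz|^2$. For a $k$-form $u$,
\begin{equation}\label{eq stretched}
\|u\|_{\st}^2=\int_{D_3}(1+t\rho)^{1-k}|u|^2\,dx\,dy.
\end{equation}
By a \emph{local parametrix} we mean a pseudo-differential operator $A$ of order $-1$ on forms, independent of $t$, that lowers degrees by one and whose Schwartz kernel has compact support in $D_3\times D_3$. Its \emph{remainder} is $1-dA-Ad$. Remainders are bounded on $L^2$ and commute with $d$. A composition of remainders is a remainder, and so is the transpose of a remainder for the pairing $\int u\wedge u'$. Since $A$ is bounded on $L^2$ and lowers degrees by one, \eqref{eq stretched} implies that
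\begin{equation}\label{eq A bound}
\|Au\|_{\st}\le C\lambda\|u\|_{\st}.
\end{equation}

\begin{lemma}\label{lem disc}
There are remainders $R$ and $R'$ such that for all forms $u$,
\[
\|\lambda^{w_0'}Ru\|\le C\|u\|_{\st}\quad\text{and}\quad\|R'u\|_{\st}\le C\|\lambda^{w_0}u\|.
\]
\end{lemma}
\begin{proof}
Let $\sigma$ be a smooth, compactly supported two-form on $\C$ with integral one. Let $K_\sigma$ be the average, with respect to $\sigma$, of the radial Poincar\'e homotopies centred at the points of $\C$. Then $1-dK_\sigma-K_\sigma d$ maps a function $u$ to the constant $\int u\sigma$, and is zero in positive degrees. On any disc that contains the support of $\sigma$, the form $K_\sigma u$ only depends on the restriction of $u$ to that disc. And $K_\sigma$ is a pseudo-differential operator of order $-1$, by \cite{CM}.

Choose such forms $\sigma^\pm$ supported in $B'^\pm$. Let $\chi\in C_c^\infty(D_2)$ equal one on $D_1$. Define a local parametrix to be $\chi K_{\eta_0}$ on one-forms. On two-forms, define it as the transpose of the restriction of $\chi K_{\sigma^-}$ to one-forms. We choose the sign so that its remainder $P_1$ is, on two-forms, the transpose of the operator $1-\chi K_{\sigma^-}d$ on functions. Then
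\begin{itemize}
\item if $u$ is a function, then $P_1u=\int u\eta_0$ on $D_1$;
\item if $u$ is a two-form that vanishes outside $D_1$, then $P_1u=(\int u)\sigma^-$.
\end{itemize}
Next, let $\chi'$ be a cutoff function equal to one on $B'^+$, and supported in a slightly larger disc that is disjoint from $B^-$. Let $P_2$ be the remainder of $\chi'K_{\sigma^+}$. On $B'^+$, the form $P_2u$ equals $\int u\sigma^+$ if $u$ is a function, and zero if $u$ has positive degree. Also, $P_2\sigma^-=\sigma^-$.

Set $R=P_2P_1$, and suppose that $\|u\|_{\st}\le1$. If $u$ is a function, then $\|Ru\|\le C$. On $B'^+$, the function $Ru$ is the constant $\int u\eta_0$, whose absolute value is at most $\lambda^{-1}$. If $u$ is a one-form, or a two-form that vanishes on $D_1$, then $\|Ru\|\le C$, and $Ru=0$ on $B'^+$. If $u$ is a two-form that vanishes outside $D_1$, then $Ru=(\int u)\sigma^-$, and $|\int u|\le C\lambda$. In each case $\|\lambda^{w_0'}Ru\|\le C$, and the first estimate follows by linearity.

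The same construction, for the discs $(B^-,B^+)$ instead of $(B'^+,B'^-)$, gives a remainder that is uniformly bounded from $\|\cdot\|_{\st}$ to $\|\lambda^{-w_0}\cdot\|$. We let $R'$ be its transpose. For the pairing $\int u\wedge u'$, the norm $\|\cdot\|_{\st}$ is self-dual, and $\|\lambda^{-w_0}\cdot\|$ is dual to $\|\lambda^{w_0}\cdot\|$. This gives the second estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop model}]
For $0\le s\le\nu$, let $\|u\|_{(s)}$ be the $L^2$-norm of
\[
\lambda^{\sum_{i>s}w_0\circ f_i}\,u
\]
for the metric $\tilde\omega+t\sum_{i=1}^s\eta_i$. Define $\|u\|'_{(s)}\geq\|u\|_{(s)}$ in the same way, with $w_0'$ in place of $w_0$. For $s=0$, these are the norms in Lemma \ref{lem weighted}. For $s=\nu$, both equal $\|\cdot\|_t$.

Let $s\geq1$, and identify $f_s^{-1}(D_3)$ with $D_3\times Y_s$ via $\Psi_s$. By Lemma \ref{lem product}, for $i\neq s$, the weights $w_0\circ f_i$ and $w_0'\circ f_i$ and the tensor $f_i^*(\rho|dz|^2)$ are pulled back from $Y_s$. And the fixed metric $\tilde\omega$ is equivalent to a product metric. So on this set, uniformly in $t$, the norms $\|\cdot\|_{(s)}$ and $\|\cdot\|_{(s-1)}$ are equivalent to the Hilbert tensor products of $\|\cdot\|_{\st}$ and $\|\lambda^{w_0}\cdot\|$, respectively, with one and the same norm on $Y_s$. Outside this set, they are equal. The analogous statements hold for the primed norms.

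Write $R'R=1-dA-Ad$, for a local parametrix $A$. Extend $R\otimes1$ and $R'\otimes1$ by the identity to operators $R_s$ and $R_s'$ on $\tZ$, and extend $A\otimes1$ by zero to an operator $A_s$. Then $R_s$ and $R_s'$ are chain maps that induce the identity on cohomology, and
\[
1=R_s'R_s+dA_s+A_sd.
\]
By Lemma \ref{lem disc} and \eqref{eq A bound},
\begin{equation}\label{eq three}
\begin{split}
\|R_su\|'_{(s-1)}&\le C\|u\|'_{(s)};\\
\|R'_su\|_{(s)}&\le C\|u\|_{(s-1)};\\
\|A_su\|_{(s)}&\le C\lambda\|u\|_{(s)}.
\end{split}
\end{equation}

We show by induction on $s$ that every exact form $\alpha$ has a primitive $\beta$ with $\|\beta\|_{(s)}\le C\lambda\|\alpha\|'_{(s)}$. The case $s=0$ is Lemma \ref{lem weighted}(a). For $s\geq1$, let $\beta'$ be the primitive of $R_s\alpha$ given by the case $s-1$. Then $\beta=R_s'\beta'+A_s\alpha$ is a primitive of $\alpha$, and it satisfies the estimate by \eqref{eq three}. The case $s=\nu$ is part (a).

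For part (b), we use the decomposition in Proposition \ref{prop filtration}. Apply $R'_\nu\cdots R_1'$ to the representative in the second claim of Lemma \ref{lem weighted}(b). By \eqref{eq three}, this gives the upper bound for $\|c\|_t$. For the lower bound, apply $R_1\cdots R_\nu$ to the harmonic representative, and use the first claim of Lemma \ref{lem weighted}(b).
\end{proof}

\subsection{A branched cover}\label{sec cover}

\begin{proof}[Proof of Theorem \ref{thm gap}]
We may assume that $\nu\geq1$ and $\dim Z\geq1$. The quotient of $Q=(\bP^1)^\nu$ by the symmetric group $S_\nu$ is $\bP^\nu$. Let $q\colon Q\to\bP^\nu$ be the quotient map, followed by a generic projective transformation. Since $\PGL_{\nu+1}(\C)$ acts transitively, Sard's theorem shows that $q$ is transverse to $f$. Also, no component of $Z$ is mapped into the branch locus of $q$. So
\[
\tZ:=\{(x,z)\in Z\times Q;\ f(x)=q(z)\}
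\]
is a compact algebraic orbifold. The projection $p\colon\tZ\to Z$ is a branched cover of degree $\nu!$, and identifies the space $Z$ with $\tZ/S_\nu$. Let $F\colon\tZ\to Q$ be the other projection. We use the notation of Subsection \ref{sec model}.

Let $\sigma$ be a K\"ahler form of area one on $\bP^1$. For some $\kappa>0$, the forms $p^*\eta$, $\kappa\sum_if_i^*\sigma$ and $\kappa\tilde\eta$ are pullbacks of cohomologous real $(1,1)$-forms on $Q$. Consider the K\"ahler forms
\[
\tilde\omega:=p^*\omega_0+\kappa\sum_if_i^*\sigma\quad\text{and}\quad\tilde\omega_t:=\tilde\omega+\kappa(t-1)\tilde\eta.
\]
By the $dd^c$-lemma on $Q$ and the assumption on $\varphi_t$,
\begin{equation}\label{eq cover potential}
p^*\omega_t=\tilde\omega_t+dd^cu_t,\quad\text{with }\|u_t\|_\infty\le Ct.
\end{equation}
The metrics $\tilde\omega_t$ and $\tilde\omega+t\tilde\eta$ are uniformly equivalent, so Proposition \ref{prop model} holds for $\tilde\omega_t$. In particular, $1/E(\tilde\omega_t)\le Ct$.

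For $0<\varepsilon\le1/2$, the form $\Omega_\varepsilon:=(1-\varepsilon)p^*\omega_t+\varepsilon\tilde\omega_t$ is K\"ahler. By Proposition \ref{prop potential} and \eqref{eq cover potential}, we have $1/E(\Omega_\varepsilon)\le Ct$, with $C$ independent of $\varepsilon$. Let $\beta$ and $\beta'$ be smooth forms on $Z$. The integral of $p^*\beta\wedge p^*d\beta'$ does not change if we replace $p^*\beta$ by its coexact part. Hence
\[
\nu!\left|\int_Z\beta\wedge d\beta'\right|\le C\sqrt t\,\|p^*d\beta\|_{\Omega_\varepsilon}\|p^*d\beta'\|_{\Omega_\varepsilon}.
\]
Because $\Omega_\varepsilon\geq\frac12p^*\omega_t$, the pointwise norms of $p^*d\beta$ and $p^*d\beta'$ stay bounded as $\varepsilon\downarrow0$. The ramification locus has measure zero, so by dominated convergence,
\[
\left|\int_Z\beta\wedge d\beta'\right|\le C\sqrt t\,\|d\beta\|_t\|d\beta'\|_t.
\]
If $\beta$ is coexact for $\omega_t$, then we can choose $\beta'$ with $d\beta'=*\bar\beta$. This proves (a).

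The norm on the cohomology of a compact K\"ahler orbifold is determined by the cup product and the Hodge and Lefschetz decompositions. So it only depends on the K\"ahler class. By \eqref{eq cover potential}, the group $S_\nu$ therefore acts isometrically on $H^*(\tZ)$, for the norm defined by $\tilde\omega_t$. For the same reason, $p^*$ is $\sqrt{\nu!}$ times an isometry from $H^*(Z)$ onto the invariant subspace. By averaging over $S_\nu$, it is enough to prove (b) and (c) for $\tZ$ and $\tilde\eta$.

We use Proposition \ref{prop model}(b). For each $l$, fix a linear right inverse of $\tilde\eta\colon H_{l-2}\to\tilde\eta H_{l-2}$. The sum of these maps has norm at most $C\lambda^2=Ct$, which gives (b). The space $\tilde\eta H^*(\tZ)$ contains $H_l$ for all $l\geq1$. So the distance from any class $c$ to this space, in the fixed norm, is at most $\sum_{l\le0}|c_l|\le C\|c\|_t$. This gives (c).
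\end{proof}

\section{Vanishing of the contribution from infinity}\label{sec infinity}

We return to the setting of Subsection \ref{sec setting}, and fix an adapted metric with K\"ahler form $\omega$. We first check that Theorem \ref{thm gap} applies to the K\"ahler quotients of $M$. Then we lift its estimates to the level sets of the moment map, and deduce Theorem \ref{thm hodge}.

\subsection{Level sets of the moment map}

We replace the functions $h_j$ by suitable powers, so that they all have the same weight $e$. We also replace $r$ by the equivalent function $|h|^{1/e}$. The bounds \eqref{eq adapted} still hold.

The action by $\C^*$ on $M^\circ:=\{h\neq0\}$ is proper, with finite stabilisers. The quotient $Z:=M^\circ/\C^*$ is compact, because $h$ is proper. It is an algebraic orbifold, covered by the quotients of the smooth quasi-projective varieties $\{h_j=1\}$ by the $e$th roots of unity. (For Higgs bundles, it is the divisor at infinity in Hausel's compactification \cite{HauselComp}.) Let $\pi\colon M^\circ\to Z$ be the quotient map, and $f\colon Z\to\bP^\nu$ the morphism induced by $h$. We often identify forms on $Z$ with their pullbacks.

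Let $J$ be the complex structure, and $V:=-JX$ the generator of the action by $\R_{>0}$. Then $Vr=r$. The invariant one-form $\theta:=d^c\log r$ on $M^\circ$ satisfies
\[
\theta(X)=1\quad\text{and}\quad d\theta=\pi^*\eta,
\]
where $\eta$ is a positive multiple of the pullback of the Fubini--Study form along $f$. Let $\mu$ be the moment map, so that $\nabla\mu=V$. We normalise it so that $\mu<0$ on $\{r\le1\}$, and write $N_t:=\mu^{-1}(t)$ for $t\geq0$.

\begin{lemma}\label{lem level}
The function $\mu$ is proper and bounded below. For $t\geq0$, every $\C^*$-orbit in $M^\circ$ meets $N_t$ in one $S^1$-orbit. On $N_t$, we have
\begin{equation}\label{eq level bounds}
r^2\asymp|X|^2\asymp1+t,\qquad|\theta|^2\le\frac C{1+t},\qquad|\pi^*\eta|\le\frac C{1+t}.
\end{equation}
The quotient K\"ahler forms $\omega_t$ on $N_t/S^1=Z$ satisfy
\[
\omega_t=\omega_0+t\eta+dd^c\varphi_t,\quad\text{with }\|\varphi_t\|_\infty\le Ct.
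\]
\end{lemma}
\begin{proof}
Where $r\geq1$, the bounds \eqref{eq adapted} give $|dr|\le C$. So $r=Vr\le C|V|$, and $|X|=|V|\asymp r$. They also give $|\theta|\le C/r$, and $|dd^c\log|h||\le C|dh|^2/|h|^2\le C/r^2$. Along a flow line of $V$ that starts in the compact set $\{r=1\}$, we have $r=\exp(s)$ and $d\mu/ds=|V|^2\asymp\exp(2s)$. This implies all claims up to and including \eqref{eq level bounds}.

The flow of $V/|V|^2$ for time $s$ maps $N_t$ to $N_{t+s}$, and preserves the fibres of $\pi$. As in the proof of the Duistermaat--Heckman theorem \cite{DH}, Cartan's formula gives
\[
\pi^*\frac{\partial\omega_t}{\partial t}=d\Bigl(\frac{\iota_V\omega}{|V|^2}\Bigr)\quad\text{on }N_t.
\]
Define $\psi_t\in C^\infty(Z)$ by $\pi^*\psi_t=\log r$ on $N_t$. The function $u=\log r-\pi^*\psi_t$ on $M^\circ$ vanishes on $N_t$, and $Vu=1$. So along $N_t$, its gradient is $V/|V|^2$, and $d^cu=\iota_V\omega/|V|^2$. We find that
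\[
\frac{\partial\omega_t}{\partial t}=\eta-dd^c\psi_t.
\]
By \eqref{eq level bounds}, the functions $\frac12\log(1+s)-\psi_s$ are uniformly bounded. We take $\varphi_t$ to be their integral over $s\in[0,t]$.
\end{proof}

Let $u$ be a form on $M$ or on $N_t$ whose pointwise norm is $S^1$-invariant. The restriction of $|u|$ to $N_t$ descends to $Z$, and we set
\[
\|u\|_t^2:=\int_Z|u|^2\,d\vol_{\omega_t}.
\]
For forms pulled back from $Z$, this is the norm in Theorem \ref{thm gap}. The generic circle orbit has length $\ell|X|$, for a constant $\ell$, and $|d\mu|=|X|$. So by the coarea formula,
\begin{equation}\label{eq coarea}
\int_{\{\mu\geq1\}}|u|^2\,d\vol=\ell\int_1^\infty\|u\|_t^2\,dt.
\end{equation}
For two such forms and $t\geq1$, the bound on $|X|$ in \eqref{eq level bounds} gives
\begin{equation}\label{eq boundary}
\left|\int_{N_t}u\wedge u'\right|\le C\sqrt t\,\|u\|_t\|u'\|_t.
\end{equation}

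\subsection{Primitives on level sets}

\begin{proposition}\label{prop primitive}
Let $\alpha$ be a smooth, closed, $S^1$-invariant $L^2$ form on $M$. For every $t\geq1$, the form $\alpha|_{N_t}$ has an invariant primitive $\beta_t$ with
\[
\|\beta_t\|_t\le C\sqrt t\,\|\alpha\|_t.
\]
In particular, $[\alpha]\in H^*_!(M)$.
\end{proposition}
\begin{proof}
The moment map is a Morse--Bott function, and its critical set is the compact fixed-point set $M^{S^1}$. It is proper and bounded below, so $\dim H^*(M)\le\dim H^*(M^{S^1})$. By the localisation theorem, this implies that $H^*_{S^1}(M)\to H^*(M)$ is surjective. Since $H^*_{S^1}(M^\circ)=H^*(Z)$, there is a closed form $c$ on $Z$ whose pullback is cohomologous to $\alpha|_{M^\circ}$.

Fix $t\geq1$. Every invariant form on $N_t$ can be written uniquely as $a+\theta\wedge b$, for forms $a$ and $b$ on $Z$. We write $\alpha|_{N_t}$ in this way. Then $b=\iota_X\alpha|_{N_t}$, so by \eqref{eq level bounds},
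\[
\|a\|_t\le C\|\alpha\|_t\quad\text{and}\quad\|b\|_t\le C\sqrt t\,\|\alpha\|_t.
\]
We have $\alpha|_{N_t}=c+d(u+\theta\wedge v)$ for some forms $u$ and $v$ on $Z$. This means that
\[
a=c+du+\eta\wedge v\quad\text{and}\quad b=-dv.
\]
By Theorem \ref{thm gap}(a), there is a form $v_1$ with $dv_1=-b$ and $\|v_1\|_t\le Ct\|\alpha\|_t$. The form $a_1:=a-\eta\wedge v_1$ is closed, and
\[
[a_1]=[c]+\eta[v-v_1],\qquad\|a_1\|_t\le C\|\alpha\|_t.
\]
This holds for every $t\geq1$, and $\inf_t\|\alpha\|_t=0$ by \eqref{eq coarea}. So Theorem \ref{thm gap}(c) implies that $[c]\in\eta H^*(Z)$.

Hence $[a_1]\in\eta H^*(Z)$ for every $t$. By Theorem \ref{thm gap}(b), there is a closed form $v_2$ with $\|v_2\|_t\le Ct\|\alpha\|_t$, such that $a_1-\eta\wedge v_2$ is exact. The latter form has norm at most $C\|\alpha\|_t$. By Theorem \ref{thm gap}(a), it equals $du_1$, with $\|u_1\|_t\le C\sqrt t\,\|\alpha\|_t$. Then
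\[
\beta_t:=u_1+\theta\wedge(v_1+v_2)
\]
is a primitive of $\alpha|_{N_t}$, and it satisfies the estimate by \eqref{eq level bounds}. The last claim follows because $N_1$ is a deformation retract of $\{\mu\geq1\}$.
\end{proof}

\subsection{The limit $t\to\infty$}

Let $\alpha$ and $\alpha'$ be forms as in Proposition \ref{prop primitive}, of complementary degrees. For $t\geq1$, their \emph{contribution from infinity} at level $t$ is
\[
I_t(\alpha,\alpha'):=\int_{N_t}\beta_t\wedge\alpha',
\]
where $N_t$ is oriented as the boundary of $M_t:=\{\mu\le t\}$. Because $\alpha'|_{N_t}$ is exact, any other primitive of $\alpha|_{N_t}$ gives the same number.

\begin{proposition}\label{prop split}
For all large enough $t$,
\begin{equation}\label{eq split}
\int_{M_t}\alpha\wedge\alpha'=[\alpha]\cdot[\alpha']+I_t(\alpha,\alpha').
\end{equation}
And $\lim_{t\to\infty}I_t(\alpha,\alpha')=0$.
\end{proposition}
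\begin{proof}
Write $\alpha=\xi+d\beta$, where $\xi$ is closed and has compact support. Then $\int_M\xi\wedge\alpha'=[\alpha]\cdot[\alpha']$. If this support lies in the interior of $M_t$, then $\beta|_{N_t}$ is a primitive of $\alpha|_{N_t}$. So \eqref{eq split} follows from Stokes' theorem.

The form $\alpha\wedge\alpha'$ is integrable, so \eqref{eq split} shows that $I_t(\alpha,\alpha')$ converges as $t\to\infty$. By Proposition \ref{prop primitive}, \eqref{eq boundary} and \eqref{eq coarea},
\[
\int_1^\infty|I_t(\alpha,\alpha')|\,\frac{dt}t\le C\int_1^\infty\|\alpha\|_t\|\alpha'\|_t\,dt<\infty.
\]
So the limit is zero.
\end{proof}

The next lemma is a case of Theorem 3 in \cite{Hitchin00}. We include the short argument.

\begin{lemma}\label{lem invariant}
Every $L^2$ harmonic form on $M$ is $S^1$-invariant.
\end{lemma}
\begin{proof}
The Hilbert space $\cH^k(M)$ is the orthogonal sum of its weight spaces. If $\alpha$ has weight $j\neq0$, then $|\alpha|$ is invariant, and $ij\alpha=d\iota_X\alpha$. Since $*\bar\alpha$ is closed, \eqref{eq boundary} gives
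\[
|j|\int_{M_t}|\alpha|^2\,d\vol=\left|\int_{N_t}\iota_X\alpha\wedge*\bar\alpha\right|\le Ct\|\alpha\|_t^2.
\]
By \eqref{eq coarea}, the right hand side goes to zero along a sequence $t\to\infty$. So $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm hodge}]
By Lemma \ref{lem invariant} and Proposition \ref{prop primitive}, the class of every $L^2$ harmonic form lies in $H^*_!(M)$. By Proposition \ref{prop split}, the map $\alpha\mapsto[\alpha]$ preserves the pairings. If $\alpha\in\cH^k(M)$, then $*\bar\alpha$ is also $L^2$ and harmonic, so
\[
\|\alpha\|^2_{L^2}=[\alpha]\cdot[*\bar\alpha].
\]
Hence the map is injective.

Surjectivity is the general fact from \cite{Anderson, SS} mentioned in the introduction. Indeed, a closed, compactly supported form differs from its harmonic part by an $L^2$-limit of exact forms. This difference pairs to zero with all closed, compactly supported forms, so it is exact by Poincar\'e duality.
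\end{proof}

\section{Hausel's conjecture}\label{sec applications}

It remains to verify the bounds \eqref{eq adapted} in our two special cases. In both, the metric is a quotient of a flat metric, and the bounds follow from an estimate for the fields in terms of their invariant polynomials.

\subsection{Higgs bundles}

We recall some properties of $\cM$ from \cite{Hitchin87, Nitsure, Simpson}. It is a smooth, connected, quasi-projective variety, on which $\C^*$ acts by scaling $\Phi$. The Hitchin map
\[
h\colon\cM\to\bigoplus_{k=2}^nH^0(\Sigma,K_\Sigma^k),\qquad(E,\Phi)\mapsto(\tr\Phi^2,\ldots,\tr\Phi^n),
\]
is a proper morphism. We choose a basis of each summand, and let $h_j$ be the resulting components of $h$. Those that come from $\tr\Phi^k$ have weight $k$.

Every stable Higgs bundle has a Hermitian metric, unique up to a constant factor once the metric on the determinant is fixed up to such a factor, for which the trace-free part of the curvature equals $-[\Phi,\Phi^*]$. We take norms with respect to this metric and a fixed conformal metric on $\Sigma$. Up to a constant factor, the length of a tangent vector to $\cM$ is the least $L^2$-norm of an infinitesimal deformation $(\dot A,\dot\Phi)$ that represents it. This metric is K\"ahler. The circle acts isometrically, and a multiple of $\|\Phi\|_{L^2}^2$ is a moment map.

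The following estimate is a version of Lemma 2.7 in Simpson's paper \cite{Simpson}.

\begin{lemma}\label{lem Simpson}
We have $\|\Phi\|_\infty\le C(1+r)$ on $\cM$.
\end{lemma}
\begin{proof}
A normal, nilpotent matrix is zero. So by homogeneity and compactness, every trace-free $n\times n$ matrix $\phi$ satisfies
\[
|\phi|^2\le C\Bigl(|[\phi,\phi^*]|+\sum_{k=2}^n|\tr\phi^k|^{2/k}\Bigr).
\]
The spaces $H^0(\Sigma,K_\Sigma^k)$ are finite-dimensional, so $\|\tr\Phi^k\|_\infty\le Cr^k$. Hence, pointwise on $\Sigma$,
\begin{equation}\label{eq matrix}
|\Phi|^2\le C\bigl(|[\Phi,\Phi^*]|+r^2\bigr).
\end{equation}
The Bochner formula for the holomorphic section $\Phi$, together with the equation for the curvature, gives
\[
-\Delta|\Phi|^2\geq C^{-1}|[\Phi,\Phi^*]|^2-C|\Phi|^2.
\]
Here $\Delta$ is the nonnegative Laplacian, and the last term comes from the curvature of $\Sigma$. At a point where $|\Phi|$ is maximal, we therefore have $|[\Phi,\Phi^*]|\le C|\Phi|$. Inserting this into \eqref{eq matrix} proves the claim.
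\end{proof}

\begin{proposition}\label{prop Hitchin adapted}
The metric on $\cM$ is adapted.
\end{proposition}
\begin{proof}
Suppose that $r\geq1$. The vector $X$ is represented by the deformation $(0,i\Phi)$. So $|X|\le C\|\Phi\|_{L^2}\le Cr$, by Lemma \ref{lem Simpson}. The derivative of $\tr\Phi^k$ along $(\dot A,\dot\Phi)$ is the holomorphic section $k\tr(\Phi^{k-1}\dot\Phi)$. So if $h_j$ has weight $k$, then
\[
|dh_j(\dot A,\dot\Phi)|\le C\|\Phi\|_\infty^{k-1}\|\dot\Phi\|_{L^2}\le Cr^{k-1}\|(\dot A,\dot\Phi)\|_{L^2}.
\]
Taking the representative of least norm gives $|dh_j|\le Cr^{k-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor Hausel}]
By Theorem \ref{thm hodge} and Proposition \ref{prop Hitchin adapted}, we have $\cH^*(\cM)\cong H^*_!(\cM)$. For $n=2$, the right hand side is zero by the main result of \cite{Hausel98}.

For general $n$, the manifold $\cM$ is diffeomorphic to a twisted character variety, which is affine. So $H^k(\cM)=0$ above the middle degree, and $H^k_c(\cM)=0$ below it. The group $\Gamma$ of $n$-torsion line bundles on $\Sigma$ acts on $\cM$ by tensor products. Garc\'ia-Prada, Heinloth and Schmitt \cite{GHS} proved that it acts trivially on the middle-degree cohomology. By duality, the same holds with compact supports. So in the middle degree, $H^*_!(\cM)$ equals $H^*_!(\cM/\Gamma)$. Heinloth \cite{Heinloth} proved that the map from compactly supported to ordinary cohomology of the $\PGL_n$-moduli space $\cM/\Gamma$ is zero. Hence $H^*_!(\cM)=0$.
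\end{proof}

\subsection{Quotients of affine cones}

\begin{proof}[Proof of Corollary \ref{cor quotient}]
The space $M$ is the geometric invariant theory quotient of $S$ for the given character, and it is projective over the affine quotient; see \cite{King}. So homogeneous generators $h_j$ of $\C[W]^K$, of degrees $e_j>0$, define a proper morphism on $M$. It is homogeneous for the action by $\C^*$ induced by scalar multiplication. The circle acts isometrically, with moment map $|x|^2/2$.

By the Kempf--Ness theorem, the only point $x\in W$ with $\mu_K(x)=0$ and $h(x)=0$ is the origin. By homogeneity, it follows that $|x|^2\le C(|\mu_K(x)|+r(x)^2)$ on $W$. So on $\mu_K^{-1}(\zeta)$, we have $|x|\le Cr$ if $r\geq1$. In the quotient metric, $|X|\le|x|$ and $|dh_j|\le C|x|^{e_j-1}$. This gives \eqref{eq adapted}. We now apply Theorem \ref{thm hodge} to the noncompact components of $M$, and the classical Hodge theorem to the compact ones.
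\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} M.~Anderson, $L^2$ harmonic forms on complete Riemannian manifolds, in \emph{Geometry and analysis on manifolds}, Lecture Notes in Math. 1339, Springer, 1988.

\bibitem{AJK} V.~Apostolov, D.~Jakobson and G.~Kokarev, An extremal eigenvalue problem in K\"ahler geometry, \emph{J. Geom. Phys.} 91 (2015).

\bibitem{Baily} W.~Baily, The decomposition theorem for $V$-manifolds, \emph{Amer. J. Math.} 78 (1956).

\bibitem{Beilinson} A.~Beilinson, On the derived category of perverse sheaves, in \emph{$K$-theory, arithmetic and geometry}, Lecture Notes in Math. 1289, Springer, 1987.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, Faisceaux pervers, \emph{Ast\'erisque} 100 (1982).

\bibitem{Carron} G.~Carron, Cohomologie $L^2$ des vari\'et\'es QALE, \emph{J. Reine Angew. Math.} 655 (2011).

\bibitem{CM} M.~Costabel and A.~McIntosh, On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, \emph{Math. Z.} 265 (2010).

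\bibitem{dCM} M.~de Cataldo and L.~Migliorini, The perverse filtration and the Lefschetz hyperplane theorem, \emph{Ann. of Math.} 171 (2010).

\bibitem{DR} P.~Dimakis and F.~Rochon, Asymptotic geometry at infinity of quiver varieties, preprint, 2024.

\bibitem{DH} J.~Duistermaat and G.~Heckman, On the variation in the cohomology of the symplectic form of the reduced phase space, \emph{Invent. Math.} 69 (1982).

\bibitem{DN} D.~Dumas and A.~Neitzke, Asymptotics of Hitchin's metric on the Hitchin section, \emph{Comm. Math. Phys.} 367 (2019).

\bibitem{Fredrickson} L.~Fredrickson, Exponential decay for the asymptotic geometry of the Hitchin metric, \emph{Comm. Math. Phys.} 375 (2020).

\bibitem{GHS} O.~Garc\'ia-Prada, J.~Heinloth and A.~Schmitt, On the motives of moduli of chains and Higgs bundles, \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{GPSS} B.~Guo, D.~H.~Phong, J.~Song and J.~Sturm, Sobolev inequalities on K\"ahler spaces, preprint, 2023.

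\bibitem{HauselComp} T.~Hausel, Compactification of moduli of Higgs bundles, \emph{J. Reine Angew. Math.} 503 (1998).

\bibitem{Hausel98} T.~Hausel, Vanishing of intersection numbers on the moduli space of Higgs bundles, \emph{Adv. Theor. Math. Phys.} 2 (1998). arXiv:math/9805071.

\bibitem{HauselS} T.~Hausel, S-duality in hyperk\"ahler Hodge theory, in \emph{The many facets of geometry}, Oxford University Press, 2010. arXiv:0709.0504.

\bibitem{HHM} T.~Hausel, E.~Hunsicker and R.~Mazzeo, Hodge cohomology of gravitational instantons, \emph{Duke Math. J.} 122 (2004).

\bibitem{Heinloth} J.~Heinloth, The intersection form on moduli spaces of twisted $\PGL_n$-Higgs bundles vanishes, \emph{Math. Ann.} 365 (2016).

\bibitem{Hitchin87} N.~Hitchin, The self-duality equations on a Riemann surface, \emph{Proc. London Math. Soc.} 55 (1987).

\bibitem{Hitchin00} N.~Hitchin, $L^2$-cohomology of hyperk\"ahler quotients, \emph{Comm. Math. Phys.} 211 (2000). arXiv:math/9909002.

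\bibitem{HW} P.~Hochs and H.~Wang, An absolute version of the Gromov--Lawson relative index theorem, arXiv:2110.00376.

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{King} A.~King, Moduli of representations of finite-dimensional algebras, \emph{Quart. J. Math. Oxford} 45 (1994).

\bibitem{KR} C.~Kottke and F.~Rochon, $L^2$-cohomology of quasi-fibered boundary metrics, \emph{Invent. Math.} 236 (2024). arXiv:2103.16655.

\bibitem{MSWW} R.~Mazzeo, J.~Swoboda, H.~Weiss and F.~Witt, Asymptotic geometry of the Hitchin metric, \emph{Comm. Math. Phys.} 367 (2019).

\bibitem{Mochizuki} T.~Mochizuki, Asymptotic behaviour of the Hitchin metric on the moduli space of Higgs bundles, preprint, 2023.

\bibitem{Nitsure} N.~Nitsure, Moduli space of semistable pairs on a curve, \emph{Proc. London Math. Soc.} 62 (1991).

\bibitem{SS} G.~Segal and A.~Selby, The cohomology of the space of magnetic monopoles, \emph{Comm. Math. Phys.} 177 (1996).

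\bibitem{Simpson} C.~Simpson, Higgs bundles and local systems, \emph{Publ. Math. IH\'ES} 75 (1992).

\end{thebibliography}

\end{document}
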